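\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}{Remark}
\newtheorem{defi}[rema]{Definition}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\TT{{\mathbb T}}
\def\cC{{\cal C}} \def\cH{{\cal H}} \def\cN{{\cal N}} \def\cO{{\cal O}}
\def\cP{{\cal P}} \def\cU{{\cal U}} \def\cV{{\cal V}}
\def\eps{\varepsilon}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\rot}{\operatorname{Rot}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\id}{\operatorname{id}}

\title{The $C^{1+\alpha}$ hypothesis in Pesin theory is \emph{optimal}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every modulus of continuity $\omega$ which is not H\"older, we build $C^{1,\omega}$ surface diffeomorphisms with a hyperbolic ergodic measure whose points have trivial stable and unstable sets. When $\omega$ is Dini, these diffeomorphisms are locally generic in the $C^{1,\omega}$ topology. We also show that the measure can be the area: every minimal translation of $\TT^2$ is topologically conjugate to an area-preserving $C^1$ diffeomorphism with non-zero Lyapunov exponents. In particular, Pesin's entropy formula fails for conservative $C^1$ diffeomorphisms. For Diophantine translations, we determine exactly which regular moduli allow this second phenomenon.
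\end{abstract}

\section{Introduction}

For a $C^{1+\alpha}$ diffeomorphism, an ergodic measure without zero Lyapunov exponents (a \emph{hyperbolic} measure) carries a good deal of geometry. Almost every point has stable and unstable manifolds \cite{Pe1}, and the measure is approximated by periodic orbits \cite{K}. If the measure is a volume, its entropy is the sum of its positive exponents \cite{Pe2}.

Part of this survives in class $C^1$. Invariant manifolds exist when the Oseledets splitting is dominated \cite{ABC}, or extends to a continuous invariant splitting of the tangent bundle \cite{CMZ}. The entropy formula holds for generic conservative diffeomorphisms \cite{T,ST}.

In general, however, the theory breaks down. Pugh \cite{Pu} found an orbit with non-zero exponents and no stable manifold. Bonatti, Crovisier and Shinohara \cite{BCS} found hyperbolic measures, carried by adding machines, whose points have trivial stable and unstable sets. Their diffeomorphisms are $C^1$-locally generic in dimension three, and they give a non-generic example in dimension two. To our knowledge these are the strongest counterexamples so far. They leave three questions open:
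\begin{itemize}
\item Is some condition weaker than H\"older continuity of the derivative, such as the Dini condition, enough for Pesin theory?
\item Can the phenomenon be locally generic on surfaces?
\item Can the measure be the volume?
\end{itemize}

A \emph{modulus} is a continuous, increasing, concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. It is \emph{H\"older} if $\omega(t)=O(t^a)$ at $0$ for some $a>0$, and \emph{Dini} if $\sum\omega(2^{-n})<\infty$. A map is $C^{1,\omega}$ if $\|Df(x)-Df(y)\|\le C\omega(|x-y|)$ in charts. We denote by $\diff^{1,\omega}(M)$ the closure of the $C^\infty$ diffeomorphisms among $C^{1,\omega}$ diffeomorphisms, for the $C^{1,\omega}$ topology. It is a Baire space.

\begin{theo}\label{t.generic}
Let $M$ be a closed surface and $\omega$ a Dini modulus which is not H\"older. There are a non-empty open set $\cU\subset\diff^{1,\omega}(M)$ and a dense $\mathrm G_\delta$ subset of $\cU$ whose elements have an ergodic measure $\mu$ with exponents $\chi^-<0<\chi^+$, such that $W^s(x)=W^u(x)=\{x\}$ for every $x$ in the support of $\mu$.
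\end{theo}

Here $W^s(x)$ is the set of all $y$ with $d(f^nx,f^ny)\to0$ as $n\to+\infty$, and $W^u(x)$ is the same set for $f^{-1}$.

\begin{coro}\label{c.sharp}
Let $\omega$ be any modulus and $M$ a closed surface. The stable manifold theorem holds for all hyperbolic measures of all $C^{1,\omega}$ diffeomorphisms of $M$ if and only if $\omega$ is H\"older.
\end{coro}

We turn to the third question. Write $\omega(t)=t^{\alpha(t)}$, and call $\omega$ \emph{regular} if $\alpha$ is non-decreasing on some interval $(0,t_0)$. Let $E_0=1$ and $E_{n+1}=e^{E_n}$, and consider the condition
\begin{equation}\label{e.series}\tag{$*$}
\sum_{n}\alpha(1/E_n)<\infty .
\end{equation}
It holds, for instance, when $\alpha(t)=1/\log\log\cdots\log(1/t)$, with any fixed number (at least two) of logarithms.

\begin{theo}\label{t.area}
Let $R_v\colon x\mapsto x+v$ be a minimal translation of $\TT^2$, and let $\lambda>0$. There is an area-preserving $C^1$ diffeomorphism $f$, conjugate to $R_v$ by an area-preserving homeomorphism, whose Lyapunov exponents for the area satisfy $\chi^+=-\chi^-\ge\lambda$.

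If $v$ is Diophantine and $\omega$ is a regular modulus satisfying \eqref{e.series}, then $f$ can be taken of class $C^{1,\omega}$.
\end{theo}

The only invariant measure of $f$ is thus the area, and it is hyperbolic. Yet \emph{every} point has trivial stable and unstable sets, there is no periodic orbit, and the entropy is zero. The three results quoted in the first paragraph fail simultaneously. Products give the same $C^1$ statement on every torus of even dimension.

Condition \eqref{e.series} cannot be weakened, because Katok's closing lemma extends slightly beyond the H\"older class.

\begin{theo}\label{t.closing}
Let $\omega$ be a regular modulus for which \eqref{e.series} fails. Any area-preserving $C^{1,\omega}$ diffeomorphism of $\TT^2$ with a hyperbolic ergodic measure has a periodic point.
\end{theo}

\begin{rema}
We do not obtain local genericity on surfaces for the $C^1$ topology. This would disprove Smale's conjecture on the $C^1$-density of hyperbolicity, and the robust tangencies that we use do not exist in that topology \cite{Mo}. Theorem~\ref{t.area} has no $C^1$-generic version, by the Ma\~n\'e--Bochi theorem \cite{Bo}. We do not know whether the area can fail to have stable manifolds for the non-H\"older moduli covered by Theorem~\ref{t.closing}.
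\end{rema}

The proof of Theorem~\ref{t.generic} follows the scheme of \cite{BD,BCS}: a self-reproducing (``viral'') property produces nested attracting and repelling disks. We combine it with Newhouse's thickness argument \cite{N} and with a rescaling near a tangency, in the spirit of \cite{GTS}. The main point is to recover almost all of the Lyapunov exponent by a perturbation which is small in the $C^{1,\omega}$ topology.

Theorem~\ref{t.area} uses successive conjugacies, as in \cite{AK}, built from shears with random phases, as in \cite{Pi}. The exponent is bounded below by an averaging argument in the spirit of \cite{H}. We apply the shears along the first half of a long orbit segment, and a reversing symmetry lets us undo them along the second half.

Sections~\ref{s.adding} to~\ref{s.model} prove Theorem~\ref{t.generic} and Corollary~\ref{c.sharp}. Theorems~\ref{t.area} and~\ref{t.closing} are proved independently in Sections~\ref{s.area} and~\ref{s.closing}.

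\section{Adding machines inside nested cages}\label{s.adding}

We begin with the inequality used to measure perturbations. By concavity of $\omega$, a smooth map $u$ with $\|Du\|\le\eps$ and $\|D^2u\|\le\eps/t$ satisfies
\begin{equation}\label{e.interp}
\|Du(x)-Du(y)\|\le\frac{2\eps}{\omega(t)}\,\omega(|x-y|).
\end{equation}
If $\omega$ is not H\"older, then $t/\omega(t)\to0$. Perturbations which are $C^1$-small and $C^2$-bounded are then $C^{1,\omega}$-small.

\begin{defi}
A \emph{cage} of period $q$ for $f$ is a pair of closed disks $R\subset\Int A$ such that $f^q(A)\subset\Int A$, $f^{-q}(R)\subset\Int R$, and the disks $A,f(A),\dots,f^{q-1}(A)$ are pairwise disjoint. Its \emph{size} is the largest diameter of these disks. It is \emph{contained} in a set if they all are. Its \emph{inside} is $\bigcup_{0\le i<q}f^i(\Int R)$.
\end{defi}

Cages persist under perturbation. The union of the disks $f^i(A)$ is forward invariant, and the inside is backward invariant. We call a periodic orbit \emph{$\lambda$-hyperbolic} if its exponents satisfy $\chi^+>\lambda$ and $\chi^-<-\lambda$. The next statement comes from \cite{BCS}; we recall its proof.

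\begin{prop}\label{p.adding}
Let $\lambda>0$. Suppose that a $C^1$ surface diffeomorphism $f$ has a sequence of cages $(A_n,R_n)$, with periods $q_n\to\infty$ and sizes tending to $0$, each contained in the inside of the previous one. Suppose that each inside contains a $\lambda$-hyperbolic periodic orbit. Then $f$ has a measure as in Theorem~\ref{t.generic}.
\end{prop}

\begin{proof}
The set $\cC=\bigcap_n\bigcup_if^i(A_n)$ is an adding machine, so it carries a unique invariant measure $\mu$. The measures on the given periodic orbits therefore converge to $\mu$. The function $\chi^+(\nu)=\inf_k\frac1k\int\log\|Df^k\|\,d\nu$ is upper semi-continuous, hence $\chi^+(\mu)\ge\lambda$. Likewise $\chi^-(\mu)\le-\lambda$.

Let $x\in\cC$ and $y\in W^s(x)$. For large $k$, the points $f^kx$ and $f^ky$ lie in the same disk $f^i(R_n)$. By backward invariance, $x$ and $y$ also lie in a common disk. As $n$ is arbitrary, $y=x$. The disks $f^i(A_n)$ give the same conclusion for $W^u(x)$.
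\end{proof}

\section{A property $\cP_\lambda$ on homoclinic tangencies}

Until the end of Section~\ref{s.model}, $\omega$ is Dini and not H\"older. Fix an oriented open disk in $M$.

\begin{defi}
A smooth diffeomorphism $g$ has \emph{property $\cP_\lambda$ in an open subset $U$} of this disk if $U$ contains:
\begin{itemize}
\item a $\lambda$-hyperbolic periodic orbit $\cO(p)$ whose eigenvalues have product $1$;
\item an orbit of tangency between $W^s(\cO(p))$ and $W^u(\cO(p))$,
\end{itemize}
and $g$ preserves the orientation along these two orbits.
\end{defi}

This property reproduces itself, with the same $\lambda$, inside small cages.

\begin{theo}\label{t.viral}
Suppose that $g$ has property $\cP_\lambda$ in $U$, with $\lambda>0$. For every $n\ge1$ and every neighborhood $\cN$ of $g$ in $\diff^{1,\omega}(M)$, there are a non-empty open set $\cV\subset\cN$, disks $R\subset A$ and $q\ge n$ such that:
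\begin{enumerate}
\item for every $h\in\cV$, the pair $(A,R)$ is a cage of period $q$ and size less than $1/n$, contained in $U$, whose inside contains a $\lambda$-hyperbolic periodic orbit;
\item the diffeomorphisms having property $\cP_\lambda$ in the inside of this cage are dense in $\cV$.
\end{enumerate}
\end{theo}

\begin{proof}[Proof of Theorem~\ref{t.generic} from Theorem~\ref{t.viral}]
A diffeomorphism supported in our disk, with a linear area-preserving saddle and a homoclinic tangency, has property $\cP_\lambda$ for some $\lambda>0$. Theorem~\ref{t.viral} with $n=1$ gives an open set $\cU$, which we call of level $1$.

Let $\cV$ be an open set of level $n$. Near each diffeomorphism given by item~2, apply the theorem again, with $n+1$ and with $U$ relatively compact in the inside of the cage. We get open subsets of $\cV$ on which a new cage is contained in the inside of the old one. A maximal disjoint family of such subsets has dense union in $\cV$. Its members are the sets of level $n+1$ in $\cV$.

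The union of the sets of level $n$ is open and dense in $\cU$. Proposition~\ref{p.adding} applies to every $f$ which lies in all these unions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.sharp}]
For H\"older moduli this is Pesin's theorem. Otherwise, let $\omega_1$ be a modulus equal to $(\log t)^{-2}$ near $0$. Then $\min(\omega,\omega_1)$ is a Dini modulus which is not H\"older, and Theorem~\ref{t.generic} applies to it.
\end{proof}

The proof of Theorem~\ref{t.viral} uses a planar model. Fix a smooth function $\beta$ with $\beta(y)=y$ on $[-1,1]$ and $\beta=0$ outside $[-2,2]$, and put
$$S_\tau(x,y)=(-y,\;x+\tau\beta(y)).$$

\begin{prop}\label{p.model}
There are a diffeomorphism $F_0$ of $\RR^2$, joined to the identity by a smooth compactly supported isotopy, a compact set $X$, and a horseshoe $K\subset\Int X$ of $F_0$, with the following properties.
\begin{enumerate}
\item If $F$ is smooth and $C^{1,\omega}$-close to $F_0$ on $X$, then the stable and unstable laminations of the continuation of $K$ have a tangency.
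\item For $\tau$ large and any positive multiple $k$ of $4$, the map $F_0\circ S_\tau^k$ coincides with $F_0$ on $X$. The origin is a saddle of this map, homoclinically related to $K$, with eigenvalues $\nu^{\pm k}$, where $\tau/2\le\nu\le\tau$. The set $X$ and the heteroclinic orbits used here stay, with their intermediate iterates by $S_\tau$, in a disk independent of $\tau$ and $k$.
\end{enumerate}
\end{prop}

The proof is postponed to Section~\ref{s.model}.

\section{Virality of the property $\cP_\lambda$ (Theorem~\ref{t.viral})}

Let $m$ be the period of $p$ and $\Lambda^{\pm1}$ its eigenvalues, with $|\Lambda|>1$. Fix $\delta\in(0,1)$ such that $(1-\delta)\log|\Lambda|>m\lambda$.

\medskip\noindent\textbf{Step I. Affine coordinates.}
A smooth germ tangent to the identity can be cut off at radius $r$ into a diffeomorphism which is $C^2$-bounded and $O(r)$-close to the identity in $C^1$. By \eqref{e.interp}, composing with it is a $C^{1,\omega}$-small perturbation.

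In this way we make $g^m$ equal to $L=\diag(\Lambda,\Lambda^{-1})$ in a chart around $p$. The local invariant manifolds move little in $C^1$, so a $C^\infty$-small perturbation near a homoclinic point restores the tangency.

Choose a small round disk $B$ around $p$ which the orbit of tangency meets only at points $L^{-j}(x_0,0)$ and $L^j(0,y_0)$, $j\ge0$, all interior to $B$. Let $g^k(x_0,0)=(0,y_0)$. Another cut-off germ, applied at the last step of this \emph{transition} $g^k$, makes it affine near $(x_0,0)$. Its linear part is $\left(\begin{smallmatrix}0&b\\c&a\end{smallmatrix}\right)$, with $-bc>0$.

\medskip\noindent\textbf{Step II. A periodic disk on which the return is a rotation.}
Let $T$ be a large integer and $\rho=|\Lambda|^{-T}$. Implied constants will not depend on $T$. Let $N$ be the least multiple of $8$ larger than $\rho^{-3}$, and let $\theta=\frac\pi2+\frac{2\pi}N$. The rotation $\rot_\theta$ has order $N$, and $\cos\theta=O(\rho^3)$.

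Given $\gamma$ close to $1$ and $e$ close to $0$, we make two modifications.
\begin{itemize}
\item We precompose $g$ with a diffeomorphism supported in $B$. It equals the homothety of ratio $\gamma$ on a fixed smaller disk, whose interior contains the above homoclinic points.
\item We modify the last step of the transition in a fixed neighborhood. The transition remains affine near $(x_0,0)$, gets the linear part $\left(\begin{smallmatrix}e&b\\c&a\end{smallmatrix}\right)$, and closes the orbit of $z_T=(x_0(\gamma\Lambda)^{-T},y_0)$ after $T$ returns to $B$ and one transition.
\end{itemize}
The period of $z_T$ is $q=mT+k$. The return map is affine near $z_T$, with linear part
$$J=G\begin{pmatrix}e\Lambda^T&b\Lambda^{-T}\\c\Lambda^T&a\Lambda^{-T}\end{pmatrix},\qquad G=\gamma^{T+1}.$$
The equation $\operatorname{tr}J=2\cos\theta$ determines $e=O(\rho^2)$ in terms of $G$. The equation $\det J=G^2(ea-bc)=1$ then has a solution $G\to(-bc)^{-1/2}$. Thus $\gamma=1+O(1/T)$, and the resulting diffeomorphisms $g_T$ can be taken to converge to $g$ in $C^\infty$.

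Define a matrix $\Phi$ by $\Phi e_2=\rho e_2$ and $\Phi e_1=\rho(\cos\theta\,e_2-Je_2)/\sin\theta$. Then
$$J\Phi=\Phi\rot_\theta,\qquad \Phi=\Psi\diag(\rho^2,\rho),$$
where $\Psi$ and $\Psi^{-1}$ are bounded. Let $D$ be the image of the unit disk by $z\mapsto z_T+\Phi z$. It has width $O(\rho^2)$ and height $O(\rho)$. Its first $q$ iterates therefore have diameter $O(\rho)$ and stay in the regions where the above formulas hold. They are pairwise disjoint and contained in $U$. In the coordinate $z$, the return map to $D$ is $\rot_\theta$.

\medskip\noindent\textbf{Step III. Insertion of the model.}
Let $\psi$ be a diffeomorphism supported in the unit disk, and let $\hat\psi$ be the corresponding diffeomorphism of $D$. The return map of $g_T\circ\hat\psi$ is $\rot_\theta\circ\psi$. With $\Delta=\diag(\rho,1)$, we have
\begin{equation}\label{e.cost}
\|D\hat\psi-I\|\le C\|\Delta(D\psi-I)\Delta^{-1}\|,\qquad\|D^2\hat\psi\|\le C\rho^{-3}\|D^2\psi\|.
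\end{equation}
The upper right entry of $D\psi$ is multiplied by $\rho$, so very strong horizontal shears are cheap.

The open disks of radius $1/N$ centered at $\zeta_i=\rot_\theta^i(\frac12,0)$, $0\le i<N$, are disjoint and cyclically permuted. On the $i$-th disk we use the coordinate $w=N(z-\zeta_i)$ and set $\psi=Z\circ\psi_i$. Elsewhere $\psi=\id$. Here $Z$ is supported in the unit disk, equals $\rot_{-2\pi/N}$ for $|w|\le\frac12$, and is $O(\rho^3)$-close to the identity in $C^2$. Near the centers, the passage from one disk to the next is thus $\rot_{\pi/2}\circ\psi_i$.

Put $\tau=\rho^{\delta-1}$, $N_0=4\lceil\rho^{-2}\rceil$ and $N_1=N-N_0$. We call $(x,y)=w/\rho^2$ the \emph{model coordinates}.
\begin{itemize}
\item For the first $N_1$ indices, let
$$\psi_i(w)=\big(w_1+\tau\rho^2\chi(w_1)\beta(w_2/\rho^2),\;w_2\big),$$
where $\chi$ is a fixed bump function, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac13,\frac13]$. On any fixed bounded set of the model coordinates, $\rot_{\pi/2}\circ\psi_i=S_\tau$.
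\item Cut the isotopy to write $F_0=F^{(N_0)}\circ\dots\circ F^{(1)}$, each factor being $O(\rho^2)$-close to the identity in $C^2$. For the last $N_0$ indices take, in model coordinates, the maps $\rot_{\pi/2}^{j-1}F^{(j)}\rot_{\pi/2}^{1-j}$, $1\le j\le N_0$. These $N_0$ passages compose to $F_0$.
\end{itemize}
Let $g'=g_T\circ\hat\psi$. In model coordinates, ${g'}^{Nq}=F_0\circ S_\tau^{N_1}$ near $X$, near the origin, and near the heteroclinic orbits of Proposition~\ref{p.model}.

The formulas give $\|\Delta(D\psi-I)\Delta^{-1}\|=O(\rho^\delta)$ and $\|D^2\psi\|=O(\rho^{-6})$. By \eqref{e.cost} and \eqref{e.interp}, the $C^{1,\omega}$ distance from $g'$ to $g_T$ is
$$O\big(\rho^\delta/\omega(\rho^{10})\big).$$
Since $\omega$ is not H\"older, $\omega(t)\ge t^{\delta/40}$ for arbitrarily small $t$. Since $\omega$ is increasing and the values of $\rho$ form a geometric sequence, $\omega(\rho^{10})\ge\rho^{\delta/2}$ for arbitrarily large $T$. For large such $T$ we get $g'\in\cN$.

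The origin of the model is a periodic point $p_0$ of $g'$. Its exponents are $\pm N_1\log\nu/(Nq)$, and they tend to $\pm(1-\delta)\log|\Lambda|/m$. So $p_0$ is $\lambda$-hyperbolic for large $T$. We now fix $T$, also taking $q\ge n$ and the iterates of $D$ of diameter less than $1/n$.

\medskip\noindent\textbf{Step IV. The open set $\cV$.}
On the annulus $\frac34\le|z|\le1$ the return map is still a rotation. An arbitrarily $C^\infty$-small radial perturbation turns $A=\{|z|\le0.9\}$ and $R=\{|z|\le0.8\}$ into a cage.

The saddle $p_0$ and the orbit of $K$ lie in a common basic set $\Gamma$, contained in the inside of the cage. On $\Gamma$, the exponents of a measure are the integrals of the continuous functions $\log\|Dg'|_{E^u}\|$ and $\log\|Dg'|_{E^s}\|$. Periodic measures are dense among the invariant measures of a basic set \cite{S}. Hence $\Gamma$ contains a second $\lambda$-hyperbolic periodic orbit. After another $C^\infty$-small perturbation, we have two such orbits $p^+,p^-$, with $\chi^++\chi^-$ positive on $p^+$ and negative on $p^-$.

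Let $\cV\subset\cN$ be a small neighborhood of the smooth diffeomorphism obtained. The cage, the set $\Gamma$ and the inequalities on $p^\pm$ persist in $\cV$, which gives item~1. Composition is continuous at smooth maps for the $C^{1,\omega}$ topology. So, by Proposition~\ref{p.model}, the continuation of $\Gamma$ has a tangency for every smooth $h\in\cV$.

\medskip\noindent\textbf{Step V. Recovering $\cP_\lambda$.}
Let $h\in\cV$ be smooth. Let $\mu_0$ be the convex combination of the measures on $\cO(p^\pm)$ for which $\int\log|\det Dh|\,d\mu_0=0$. Take a smooth family $h_t$, with $h_0=h$, which keeps both orbits and multiplies the derivative by $e^t$ at one point of $\cO(p^+)$, leaving it unchanged at their other points.

Fix a small $t_0>0$. The mean logarithmic Jacobian of $\mu_0$ has opposite signs for $t=t_0$ and $t=-t_0$. Choose a periodic point $p'\in\Gamma$ whose measure is very close to $\mu_0$. Its continuation shows the same change of sign, and it is $\lambda$-hyperbolic for all $|t|\le t_0$. For some such $t$, the product of its eigenvalues is therefore $1$. We replace $h$ by this $h_t$.

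Let $z$ be a point of tangency of $\Gamma$. It does not belong to $\Gamma$, so a small disk $V$ around $z$ avoids $\Gamma$ and the other iterates of $z$. The local invariant manifolds of $\Gamma$ are $C^1$-limits of those contained in $W^u(\cO(p'))$ and $W^s(\cO(p'))$. We thus find $z'\in W^u(\cO(p'))$ and $z''\in W^s(\cO(p'))$ arbitrarily close to $z$, with arbitrarily close tangent lines, such that the past of $z'$ and the future of $z''$ avoid $V$.

Postcompose $h$ with a diffeomorphism supported in $V$, $C^\infty$-close to the identity, which sends $z'$ and its tangent line to $z''$ and its tangent line. This creates a homoclinic tangency for $\cO(p')$. Its orbit lies in the inside of the cage, by backward invariance. This proves item~2. \qed

\section{Construction of the model}\label{s.model}

\begin{proof}[Proof of Proposition~\ref{p.model}]
Let $I=[-0.002,1.002]$, $I_*=[0.498,0.502]$, $\phi_0(t)=0.49t$, $\phi_1(t)=0.51+0.49t$ and $I_i=\phi_i(I)$. On a small compact neighborhood $X$ of the three rectangles $I_0\times I$, $I_1\times I$ and $I_*\times I$, define
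$$F_0(x,y)=\begin{cases}(\phi_i^{-1}(x),\phi_i(y))&\text{near }I_i\times I,\quad i=0,1,\\ (y+(x-\frac12)^2,\;1-x)&\text{near }I_*\times I.\end{cases}$$
This is an orientation-preserving embedding. The first two branches define a horseshoe $K$, with a fixed point $o=(0,0)$.

\medskip\noindent\emph{Distortion.}
Let $F$ be $\eta$-close to $F_0$ in $C^{1,\omega}$. Its local stable manifolds are almost vertical graphs $x=s(y)$ over $I$, ordered by their itineraries. Those whose itinerary begins with a finite word $w$ span a strip, bounded by two of them, $s_w^-<s_w^+$. In the same way, the local unstable manifolds $y=u(x)$ define strips bounded by $u_w^-<u_w^+$.

Take two points in the stable strip of a word of length $n$. Their $j$-th iterates are at distance $d_j\le C(2^{-j}+2^{j-n})$. Let $\sigma_j$ be the difference of the slopes of the $j$-th images of the horizontal direction at these points. Since $DF_0$ is constant on each branch,
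$$\sigma_0=0,\qquad\sigma_{j+1}\le\sigma_j/2+C\eta\,\omega(d_j).$$
The logarithms of the expansions at step $j$ differ by at most $C\sigma_j+C\eta\,\omega(d_j)$. By the Dini condition, the total is $O(\eta)$.

Hence, up to factors tending to $1$ with $\eta$, uniformly in $w$: the width of a strip is constant along it, its two substrips have relative width $0.49$, and the gap between them has relative width $0.02$. The same holds for unstable strips.

\medskip\noindent\emph{Tangency.}
Write $F=(F_1,F_2)$ and set
$$D(s,u)=\min_{x\in I_*}\,(F_1-s\circ F_2)(x,u(x)).$$
The function $F_1-s\circ F_2$ is $C^1$-close to $y+(x-\frac12)^2$, up to a constant. So the minimum is attained in the interior of $I_*$, and $D(s,u)=0$ gives a tangency. Moreover, if one moves $s$ across a strip or a gap, $D$ decreases by approximately its width. If one moves $u$, it increases in the same way.

Call two words $w,w'$ \emph{linked} if
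$$D(s_w^+,u_{w'}^-)\le0\le D(s_w^-,u_{w'}^+).$$
The empty words are linked. Suppose that $w,w'$ are linked, that the ratio of the widths of their strips is in $[\frac13,3]$, and that the strip of $w$ is the wider one. If neither $w0$ nor $w1$ were linked to $w'$, we would have
$$D(s_{w1}^-,u_{w'}^+)<0<D(s_{w0}^+,u_{w'}^-).$$
This is impossible, since the gap of $w$ is less than a tenth of the width of $w'$. The case where $w'$ is wider is symmetric.

Subdividing the wider strip keeps the ratio in $[\frac13,3]$. We get linked words of arbitrarily large lengths, and in the limit a pair with $D(s,u)=0$. This proves item~1.

\medskip\noindent\emph{The saddle at the origin.}
Translate the whole picture into the quadrant $\{x>3,\,y>3\}$. There, $S_\tau^k=\id$ when $4$ divides $k$. The point $a^u=o+(0.495,0)$ lies on $W^u(o)$, outside $X$. The point $a^s=o+(0,0.495)$ lies on $W^s(o)$, outside $F_0(X)$.

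Extend $F_0$ by the identity near the origin. Require also that it send a small horizontal segment through $a^u$ to a vertical segment through $(\frac12,0)$, and a small vertical segment through $(0,\frac12)$ to a horizontal segment through $a^s$. We have prescribed an orientation-preserving embedding of six disjoint disks. By the disk theorem, it extends to the end of a compactly supported isotopy of the plane.

For $|y|\le1$, the map $S_\tau$ is linear, with eigenvalues $\nu^{\pm1}$, where $\nu+\nu^{-1}=\tau$. Consider its eigensegments $\ell^u=[-1,1]\cdot(-1/\nu,1)$ and $\ell^s=[-1,1]\cdot(1,-1/\nu)$. For large $\tau$, their images by the homothety of ratio $\nu^{-k}$ lie in the region where $F_0=\id$. Therefore, for $F_0\circ S_\tau^k$, we have $\ell^s\subset W^s(0)$ and $F_0(\ell^u)\subset W^u(0)$.

As $\tau\to\infty$, the segments $\ell^s$ and $\ell^u$ converge to segments of the axes. So $\ell^s$ crosses $W^u(o)$ transversally near $(\frac12,0)$, and $F_0(\ell^u)$ crosses $W^s(o)$ transversally near $a^s$. Along these two heteroclinic orbits, $S_\tau$ acts either as a rotation or inside $\ell^s\cup\ell^u$. This gives item~2.
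\end{proof}

\section{Translations with non-zero exponents}\label{s.area}

We prove Theorem~\ref{t.area}. Let $\cH$ be the group of smooth area-preserving diffeomorphisms $H$ of $\TT^2$ such that $H(-x)=-H(x)$, and let $f_H=HR_vH^{-1}$. The function $P=DH$ takes values in $SL(2,\RR)$ and is even. Put
$$\ell_H(x;i,j)=\log\|P(x+jv)P(x+iv)^{-1}\|=\log\|Df_H^{j-i}(H(x+iv))\|.$$
This is a pseudo-distance in $(i,j)$.

The exponents of $f_H$ vanish. We measure instead the growth obtained when one may restart the product of derivatives, at a cost $\kappa$ each time:
$$V_\kappa(x,n)=\max_{0=t_0<\dots<t_k=n}\ \sum_{j=1}^k\big(\ell_H(x;t_{j-1},t_j)-\kappa\big).$$
Concatenating subdivisions, or adding one point to a subdivision, gives
\begin{equation}\label{e.add}
0\le V_\kappa(x,n+n')-V_\kappa(x,n)-V_\kappa(x+nv,n')\le|\kappa|.
\end{equation}
So $G_\kappa(H)=\lim\frac1n\int V_\kappa(x,n)\,dx$ exists and is non-negative, and
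$$\int V_\kappa(x,n)\,dx\ge nG_\kappa(H)-|\kappa|.$$
Cut each interval of a subdivision at the multiples of $k$. This leaves at most two incomplete pieces in each interval, whence
\begin{equation}\label{e.lower}
G_\kappa(H)\le\frac1k\int\log\|Df_H^k\|\,dx\qquad\text{if }\kappa\ge2k\log\sup\|Df_H\|.
\end{equation}

Recall that $v$ is \emph{Diophantine} if $d(\langle j,v\rangle,\ZZ)\ge c|j|^{-a}$ for some $c,a>0$ and all non-zero $j\in\ZZ^2$. In the following statement, $C$ depends only on $v$, on $B$ and, in case (b), on $\eps$.

\begin{prop}\label{p.step}
Let $H\in\cH$ satisfy $\|Df_H\|\le B$ and $\|DH\|,\|D^2H\|\le N$, where $N\ge C$ is an integer. Assume one of the following:
\begin{itemize}
\item[(a)] $1/N\le\eps\le1$ and $\kappa=\log(16/\eps^2)$;
\item[(b)] $H=\id$, $\eps\ge6$ and $\kappa=-\log(\eps/6)$.
\end{itemize}
For every large enough integer $L$ there is $H'\in\cH$ such that:
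\begin{enumerate}
\item $H'$ and ${H'}^{-1}$ are uniformly $1/N$-close to $H$ and $H^{-1}$;
\item $\|Df_{H'}-Df_H\|\le C\eps$;
\item $G_{\kappa'}(H')\ge G_\kappa(H)-C/N-3\kappa'/L$ for every $\kappa'\ge0$.
\end{enumerate}
If $v$ is Diophantine, any $L\ge N^C$ is large enough. In that case we also have $\|D^2f_{H'}\|\le L^C$ and $\|DH'\|,\|D^2H'\|\le e^{CL}$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t.area} from Proposition~\ref{p.step}]
Start from $H_0=\id$ in case (b), with $\eps_0=6e^{\lambda+1}$, so that $G_{\kappa_0}(H_0)=\lambda+1$. For any large $N_0$ and $L_1$ we get $H_1$, with $\|Df_{H_1}\|\le B-1$, where $B$ does not depend on $N_0$ or $L_1$. This fixes $B$ and $C$.

For $n\ge1$, pass from $H_n$ to $H_{n+1}$ by case (a), with parameters $N_n,\eps_n,\kappa_n,L_{n+1}$. We require $\eps_n\ge1/N_n$ and
\begin{equation}\label{e.req}
\sum_{n\ge1}C\eps_n\le1,\qquad\sum_{n\ge0}\frac C{N_n}\le\frac12,\qquad\sum_{n\ge1}\frac{3\kappa_n}{L_n}\le\frac12 .
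\end{equation}
For this it is enough to take $\eps_n=2^{-n}/C$, and then $N_0,L_1,N_1,L_2,\dots$ successively large.

The maps $H_n$ and $H_n^{-1}$ converge uniformly, so $H=\lim H_n$ is an area-preserving homeomorphism. The maps $f_n=f_{H_n}$ satisfy $\|Df_n\|\le B$ and converge in $C^1$ to $f=HR_vH^{-1}$. Moreover $G_{\kappa_n}(H_n)\ge\lambda$ and $\kappa_n\to\infty$. By \eqref{e.lower}, $\frac1k\int\log\|Df^k\|\ge\lambda$ for every $k$. Since the area is ergodic, $\chi^+\ge\lambda$.

Now let $v$ be Diophantine and let $\omega$ be regular and satisfy \eqref{e.series}. Take $C$ to be an integer and choose, for $n\ge1$,
$$N_n=\lceil e^{CL_n}\rceil,\qquad L_{n+1}=N_n^C,\qquad t_n=L_{n+1}^{-4C},\qquad\eps_n=2^{-n}\omega(t_n).$$
Then $\log(1/\eps_n)\le n+C'\alpha(t_n)L_n$ for some constant $C'$. If $L_1\ge E_{n_0}$, then $t_n\le1/E_{n_0+n}$, so $\alpha(t_n)\le\alpha(1/E_{n_0+n})$. By \eqref{e.series}, all our requirements hold when $N_0$ and $n_0$ are large.

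We also have $\omega(t_n)\ge t_n^{1/2}$, hence $\|D^2(f_{n+1}-f_n)\|\le2L_{n+1}^C\le C\eps_n/t_n$. By \eqref{e.interp}, the derivative of $f_{n+1}-f_n$ has modulus of continuity $2^{1-n}C\omega$. So $f$ is $C^{1,\omega}$.
\end{proof}

The proof of Proposition~\ref{p.step} needs two lemmas.

\begin{lemm}\label{l.shear}
Let $S=\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$, where $a=\eps\cos\theta$, $b=\eps\cos\theta'$, and $\theta,\theta'$ are independent uniform angles. Let $u$ be a unit vector. If $\eps\le1$ and $A\in SL(2,\RR)$, then
$$\mathbb E\log|ASu|\ge\log\|A\|-\log(16/\eps^2).$$
If $\eps\ge1$, then $\mathbb E\log|Su|\ge\log(\eps/6)$.
\end{lemm}

\begin{proof}
By Jensen's formula, $\mathbb E\log|p+q\cos\theta|\ge\log(\max(|p|,|q|)/2)$. Applying this twice, a polynomial of degree at most one in each of $\cos\theta$ and $\cos\theta'$, with largest coefficient $c$, has mean logarithm at least $\log(|c|/4)$.

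Choose $\xi$ with $|\xi|=\|A\|$ and $|Aw|\ge|\langle\xi,w\rangle|$ for all $w$. We have
$$\langle\xi,Su\rangle=\langle\xi,u\rangle+a\,\xi_1u_2+b\,\xi_2u_1+ab\,\xi_1u_1 .$$
Since $\sum_{i,j}(\xi_iu_j)^2=|\xi|^2$, one of these four coefficients has absolute value at least $|\xi|/4$. This gives the first bound. For the second, take $\xi=e_1$: as a polynomial in the cosines, the expression has a coefficient of size at least $\eps/\sqrt2$.
\end{proof}

\begin{lemm}\label{l.tower}
For $L\ge N\ge2$, there are $r>0$ and finitely many points $c$ with the following property. If $Q=(-r/2,r/2)^2$, the squares $\pm(c+tv+Q)$, $0\le t\le L$, are pairwise disjoint and have total area at least $1-1/N$. If $v$ is Diophantine, one can take $r\ge L^{-C}$.
\end{lemm}

\begin{proof}
By Dirichlet's theorem, there are $k\ge(10LN)^2$ and $p\in\ZZ^2$ with $\gcd(p_1,p_2,k)=1$ and $|v-p/k|_\infty\le k^{-3/2}$. In the Diophantine case we can take $k\le L^C$.

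Translation by $p/k$ splits the grid $(\frac1k\ZZ/\ZZ)^2$ into cycles of length $k$. The map $x\mapsto-x$ either exchanges a cycle with another one or acts on it as a reflection. So we can choose segments of $L+1$ consecutive points which, together with their opposites, are disjoint and miss at most $2L+2$ points of each cycle.

Let the points $c$ be their initial points, and let $r=k^{-1}-2Lk^{-3/2}$. Then $c+tv+Q$ lies in the square of side $1/k$ centered at $c+tp/k$, and the lemma follows.
\end{proof}

We also use uniform equidistribution. For a Lipschitz function $\varphi$, every Birkhoff average of length $n$ under $R_v$ is within $e(n)\operatorname{Lip}(\varphi)$ of $\int\varphi$. Here $e(n)\to0$, and $e(n)\le Cn^{-1/C}$ if $v$ is Diophantine. (Replace $\varphi$ by a Fej\'er mean and sum the geometric series.) In particular, orbit segments of length $n$ are $\rho$-dense once $e(n)<\rho^3$.

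\begin{proof}[Proof of Proposition~\ref{p.step}]
In the Diophantine case, each condition ``$L$ large'' below is satisfied when $L\ge N^C$. Write $G=G_\kappa(H)$, and note that
$$0\le G\le C,\qquad|\kappa|\le CN,\qquad\|P(x)P(y)^{-1}-I\|\le N^2|x-y|.$$

\noindent\textbf{Step I. Almost symmetric towers.}
Apply Lemma~\ref{l.tower}. For $L$ large, $r\le L^{-1/2}\le N^{-5}$. For each point $c$, choose $n\in[L-L/N,L]$ such that $d(2c+nv,0)\le N^{-3}$. The \emph{tower} of $c$ consists of the squares $c+tv+Q$, $0\le t\le n$. Put $P_t=P(c+tv)$ and $n'=\lfloor n/2\rfloor$. Since $P$ is even,
\begin{equation}\label{e.mirror}
\|P_{n-t}-P_t\|\le N^{-2}\qquad(0\le t\le n).
\end{equation}

Let $n_1=N^2$. Use \eqref{e.add} with blocks of length $n_1$, and average over the $n_1$ possible offsets:
$$V_\kappa(c,n')\ge\frac1{n_1}\sum_{t=0}^{n'-n_1}V_\kappa(c+tv,n_1)-2|\kappa| .$$
The function $V_\kappa(\cdot,n_1)/n_1$ is $CN^2$-Lipschitz, and its integral is at least $G-C/N$. By equidistribution, for $L$ large,
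\begin{equation}\label{e.V}
V_\kappa(c,n')\ge n'(G-C/N).
\end{equation}
Let $0=t_0<\dots<t_k=n'$ be a subdivision realizing $V_\kappa(c,n')$.

\medskip\noindent\textbf{Step II. Shears along the first half.}
Let $\chi$ be compactly supported in $Q$ and equal to $1$ on $(1-1/N)Q$, with derivatives of order $j\le3$ bounded by $C(N/r)^j$. Let $s=r/L^2$.

For $t\in\{t_0,\dots,t_{k-1}\}$, use on $Q$ the coordinates $y=P_tz$. Let $\phi_t$ be the composition of the time-one maps of the Hamiltonians
$$\eps s^2\chi(P_t^{-1}y)\cos(y_i/s+\theta_{t,i}),$$
first with $i=1$ and then with $i=2$. For the other $t<n'$, let $\phi_t=\id$. The derivatives of order $j\le3$ of these Hamiltonians are at most $C\eps s^{2-j}$. So, in the coordinates $y$,
\begin{equation}\label{e.kick}
|\phi_t^{\pm1}-\id|\le Cs,\qquad\|D\phi_t^{\pm1}-I\|\le C\eps,\qquad\|D^2\phi_t^{\pm1}\|\le C/s.
\end{equation}
Put $w_0=\id$ and $w_{t+1}=\phi_t\circ w_t$ for $t<n'$.

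The total displacement is at most $CsNL$. Hence the points of $Q'=(1-2/N)Q$ never leave the region $\chi=1$, where the time-one maps are exact shears. For $z\in Q'$ we get
$$P_{n'}\,Dw_{n'}(z)\,P_0^{-1}=A_kS_{k-1}\cdots A_2S_1A_1S_0,\qquad A_j=P_{t_j}P_{t_{j-1}}^{-1}.$$
Here $S_j$ is a product of two shears whose slopes are $\pm\eps\cos(y_i/s+\theta_{t_j,i})$.

Take the phases independent and uniform. The position $y_i$ at which a shear is applied depends only on the earlier phases. So the $S_j$ are independent and distributed as in Lemma~\ref{l.shear}. Applying that lemma $k$ times, we find that the expected logarithm of the norm of the product is at least $V_\kappa(c,n')$. By Fubini's theorem, we can fix the phases so that
\begin{equation}\label{e.mean}
\frac1{|Q'|}\int_{Q'}\log\|P_{n'}Dw_{n'}(z)P_0^{-1}\|\,dz\ge V_\kappa(c,n').
\end{equation}

\noindent\textbf{Step III. Undoing them along the second half.}
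Put $w_t=w_{n-t}$ for $n'<t\le n$. Define $h$ on each tower by
$$h(c+tv+z)=c+tv+w_t(z).$$
Define it on the opposite towers by $h(-x)=-h(x)$, and let $h=\id$ elsewhere. Then $h\in\cH$, and $h$ is the identity on the first and last square of each tower. Let $H'=H\circ h$. Item~1 holds because $h$ moves points by at most $2r$.

We have $f_{H'}=f_H\circ\psi$, where $\psi=H\phi H^{-1}$ and $\phi=R_v^{-1}hR_vh^{-1}$. The map $\phi$ is the identity outside the towers. On each square it is either the identity or conjugate to some $\phi_t^{\pm1}$ by a map $z\mapsto x_0\pm z$.

In the latter case, by \eqref{e.mirror} and evenness, $P$ is $CN^{-2}$-close on this square to $P_t$ or to $P_{t+1}$. As $\|P_{t+1}P_t^{-1}\|\le B$, we get $\|P(x)P_t^{-1}\|\le C$ there. Now
$$D\psi(Hx)-I=P(\phi x)\,(D\phi(x)-I)\,P(x)^{-1}+\big(P(\phi x)P(x)^{-1}-I\big).$$
By \eqref{e.kick}, this has norm at most $C\eps+CN^2r\le C\eps$. Since $\|D^2f_H\|\le CN^3$ and $|\psi-\id|\le2Nr$, item~2 follows.

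In the Diophantine case, \eqref{e.kick} also gives $\|D^2f_{H'}\|\le N^C/s\le L^C$. For $x$ in the first square of a tower and $0\le t\le n$, we have $H'(x+tv)=f_{H'}^t(H(x))$. Outside the towers, $H'=H$. The chain rule now bounds $DH'$ and $D^2H'$ by $e^{CL}$.

\medskip\noindent\textbf{Step IV. The new growth rate.}
For $x=c+z$ with $z\in Q'$, we have
$$\ell_{H'}(x;0,n')\ge\log\|P_{n'}Dw_{n'}(z)P_0^{-1}\|-C$$
and $\ell_{H'}(x;0,n)=\ell_H(x;0,n)\le2\log N$. By the triangle inequality, \eqref{e.V} and \eqref{e.mean}, the mean over $c+Q'$ of
$$\ell_{H'}(x;0,n')+\ell_{H'}(x;n',n)$$
is at least $L(G-C/N)$. By symmetry, the same bound holds for the opposite tower.

Subdivide a long orbit segment at the times $0,n',n$ of each complete passage through a tower (at the mirror times for the opposite towers). This costs $3\kappa'$ per passage, and the omitted terms $\ell_{H'}$ are non-negative. The first squares of all the towers have total area between $(1-1/N)/(L+1)$ and $1/(L+1)$, and $|Q'|\ge(1-4/N)|Q|$. Integrating over the initial point gives item~3.
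\end{proof}

\section{A closing lemma beyond the H\"older class}\label{s.closing}

We prove Theorem~\ref{t.closing}. Let $\mu$ be ergodic, with exponents $\pm\lambda$, $\lambda>0$, and let $b=\log\sup\|Df\|$. The constants $C$ depend only on $f$, $\mu$ and $\omega$. For an Oseledets regular point $x$, let $u_i$ and $s_i$ be the images by $Df^i(x)$ of unit vectors of $E^u(x)$ and $E^s(x)$.

\medskip\noindent\textbf{Step I. A range of times with little cancellation.}
Let $T_k$ be the least power of $2$ with $T_k\ge E_k$, and let $\Lambda_k=T_k^{-1}\int\log\|Df^{T_k}\|\,d\mu$. This sequence is non-increasing and non-negative. Fix a small $c>0$. Since \eqref{e.series} fails, there are arbitrarily large $k$ such that
$$\Lambda_k-\Lambda_{k+2}+k^{-2}\le c\,\alpha(1/E_{k+4}).$$
Take such a $k$, and put $T=T_k$, $N=T_{k+2}/4$, $a=\alpha(1/E_{k+4})$ and $\beta=100ca$.

For multiples $i\le j$ of $T$, let
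$$\Sigma(i,j)=\sum_{i\le t<j,\ T\mid t}\log\|Df^T(f^tx)\|,\qquad D(i,j)=\Sigma(i,j)-\log\|Df^{j-i}(f^ix)\|.$$
The defect $D$ is non-negative and superadditive. Call $x$ \emph{bad} if $D(-n,n)>\beta n$ for some positive multiple $n\le N$ of $T$.

Suppose that $f^tx$ is bad for $\nu$ multiples $t$ of $T$ in $[N,3N)$. By Vitali's covering lemma, the corresponding intervals contain a disjoint subfamily of total length at least $T\nu/3$. Hence $D(0,4N)\ge\beta T\nu/6$. Integrating,
$$\mu(\text{bad})\le12(\Lambda_k-\Lambda_{k+2})/\beta\le0.12.$$

Call a regular point \emph{good} if it is not bad, if the angle between $E^s$ and $E^u$ is at least $\theta_0$, and if
$$|u_i|,|s_{-i}|\ge e^{\lambda i/2},\qquad|u_{-i}|,|s_i|\le e^{-\lambda i/2}\qquad(i\ge T).$$
For a fixed small $\theta_0$ and all large $k$, the good points have measure at least $\frac12$.

\medskip\noindent\textbf{Step II. Tempered constants.}
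Define
$$K(x)=\frac1{\sin\angle(E^s(x),E^u(x))}\ \sup_{i\ge0}\ \max\left(\frac{|s_i|}{|u_i|},\frac{|u_{-i}|}{|s_{-i}|}\right).$$
We claim that, for $x$ good and $|j|\le N/C$,
\begin{equation}\label{e.K}
K(f^jx)\le e^{C(\beta|j|+T)}.
\end{equation}

Let $g_i=\log(|u_i|/|s_i|)$. The supremum in $K(f^jx)$ is taken over the numbers $e^{g_j-g_i}$ for $i\ge j$, and $e^{g_i-g_j}$ for $i\le j$. Since $x$ is good and $|g_j|\le2b|j|$, these are at most $1$ when $|i|\ge m_0:=T+2b|j|/\lambda$. It remains to treat $|i|\le m_0$.

Let $m$ be the least multiple of $T$ above $100bm_0/\lambda$. Let $\tilde u,\tilde s$ be the orthonormal vectors at $f^{-m}x$ which are most expanded and most contracted by $Df^{2m}$. Denote their images at $f^ix$ by $\tilde u_i,\tilde s_i$.

For multiples $i\le i'$ of $T$ in $[-m,m]$, both $\log(|\tilde u_{i'}|/|\tilde u_i|)$ and $\log(|\tilde s_i|/|\tilde s_{i'}|)$ are at most $\Sigma(i,i')$. Over the whole interval they equal $\Sigma(-m,m)-D(-m,m)$. So they are also at least $\Sigma(i,i')-\beta m$. Put $D'=\beta m+2bT$. Using that $f$ preserves the area, we deduce for all $-m\le i\le i'\le m$ that
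\begin{equation}\label{e.tilde}
|\tilde u_{i'}|\ge e^{-D'}|\tilde u_i|,\qquad|\tilde s_{i'}|\le e^{D'}|\tilde s_i|,\qquad\sin\angle(\tilde u_i,\tilde s_i)\ge e^{-D'}.
\end{equation}

Write $u_i=p\tilde u_i+q\tilde s_i$. Then $|q|\le|u_{-m}|\le e^{-\lambda m/2}$. For $|i|\le m_0$, since $c$ is small,
$$|q\tilde s_i|/|u_i|\le e^{-\lambda m/2+D'+bm_0}\le e^{-D'}/10 .$$
Reversing time gives the same comparison between $s_i$ and a fixed multiple of $\tilde s_i$. So \eqref{e.tilde} holds for $u_i,s_i$ on $[-m_0,m_0]$, up to a factor $2$. This proves \eqref{e.K}.

\medskip\noindent\textbf{Step III. Closing.}
Let $w=e^{-T^2}$. Divide the good points into at most $Cw^{-4}$ classes, within which the position varies by at most $w^2$ and the direction $E^u$ by at most $\theta_0/2$. By recurrence for $f^T$, there are good points $x$ and $f^nx$ in the same class, with $T\le n\le e^{5T^2}\le N/C$.

For $0\le i\le n$, put
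$$x_i=f^ix,\qquad d_i=\min(i,n-i),\qquad w_i=w\,(|s_i|+|u_i|/|u_n|).$$
Then $w_i\le we^{CT-\lambda d_i/2}$, and this bound exceeds $1/E_{k+4}$. As $\omega$ is regular, $\omega(w_i)\le(we^{CT-\lambda d_i/2})^a$. Apply \eqref{e.K} at $x$ and at $f^nx$, and fix $c$ so small that $C\beta\le a\lambda/4$. We obtain
$$\eta:=\sum_{i<n}K(x_{i+1})\,\omega(w_i)\le Ca^{-1}e^{CT-aT^2}.$$
Since $a\ge k^{-2}$, this tends to $0$ as $k\to\infty$.

Let $\Xi$ be the set of sequences $(\xi_0,\dots,\xi_n)$ in $\RR^2$ with $|\xi_i|\le w_i$. For $\xi\in\Xi$, write
$$f(x_i+\xi_i)-x_{i+1}-Df(x_i)\xi_i=p_is_{i+1}+q_iu_{i+1}.$$
The left side has norm at most $Cw_{i+1}\omega(w_i)$. By the definitions of $K$ and $w_i$, the term $|p_j||s_i|$ for $j<i$, and the term $|q_j||u_i|$ for $j\ge i$, are at most $CK(x_{j+1})\omega(w_j)w_i$. So the vectors
$$\zeta_i=\sum_{j<i}p_js_i-\sum_{i\le j<n}q_ju_i$$
satisfy $|\zeta_i|\le C\eta w_i$.

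Let $\xi'_i=\zeta_i+ps_i+qu_i/|u_n|$, where $p,q$ are determined by $x_0+\xi'_0=x_n+\xi'_n$. The vectors $s_0$ and $u_n/|u_n|$ make an angle at least $\theta_0/2$, while $s_n$ and $u_0/|u_n|$ are very short. Hence $|p|,|q|\le C(w^2+\eta w)$, and $\xi'\in\Xi$ for large $k$.

By Brouwer's theorem, the continuous map $\xi\mapsto\xi'$ has a fixed point. For this point, $f(x_i+\xi_i)=x_{i+1}+\xi_{i+1}$ for all $i<n$, and $x_n+\xi_n=x_0+\xi_0$. This is a periodic orbit. \qed

\end{document}
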